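# The congruence property in orbifold theory without rationality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dong and Ren proved that the modular group acts through a congruence quotient on the twisted trace functions of a rational, $C_2$-cofinite, self-dual vertex operator algebra of CFT type. We remove rationality and self-duality, and weaken $C_2$-cofiniteness to the quasi-lisse condition. The representation generated by the twisted trace functions is always a sum of congruence representations tensored with symmetric powers of $\mathbb C^2$. Every twisted trace function is a sum of congruence quasimodular forms. The main tool is an unbounded denominators theorem for logarithmic vector-valued modular forms.

## 1. Introduction

### Setting

Let $\Gamma=SL_2(\mathbb Z)$, $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $q=e^{2\pi i\tau}$. Let $V$ be a vertex operator algebra of CFT type with central charge $c_V$, and let $G$ be a finite group of automorphisms of $V$.

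Following [AK], $V$ is *quasi-lisse* if it is strongly finitely generated and the Poisson variety of $V/C_2(V)$ has finitely many symplectic leaves. Every $C_2$-cofinite $V$ is quasi-lisse, and so are the simple affine vertex operator algebras at admissible level.

Let $g,h\in G$ commute. Let $M$ be an irreducible ordinary $g$-twisted module with an invertible operator $\psi$ such that $\psi Y_M(v,z)\psi^{-1}=Y_M(hv,z)$. Its twisted trace function is
$$Z_M(v,(g,h),\tau)=\operatorname{tr}_M o(v)\,\psi\, q^{L(0)-c_V/24}.$$
Let $V=\bigoplus_k V_{[k]}$ be Zhu's square-bracket grading. The group $\Gamma$ acts on functions on $V\times\mathbb H$ that are linear in $V$ by
$$(S|\gamma)(v,\tau)=(c\tau+d)^{-k}S(v,\gamma\tau),\qquad v\in V_{[k]}.$$
Let $\mathcal W$ be the span of the $\Gamma$-translates of all twisted trace functions, and let $\rho$ be the resulting representation.

### Previous results

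*The rational case.* Dong and Ren [DR], building on [Z], [DLM] and [DLN], proved that $\ker\rho$ is a congruence subgroup when $V$ is rational, $C_2$-cofinite and self-dual. Riesen [R], using work of McRae, has since shown that $V^G$ inherits these properties for every finite $G$. Sun and Yang [SY] proved regularity of $V^G$ without self-duality.

Calegari, Dimitrov and Tang [CDT] found an arithmetic route to congruence properties. They proved that a component of a vector-valued modular form with integer coefficients is a congruence modular form, provided that $T$ acts semisimply. They posed the non-semisimple, or logarithmic, case as their Question 7.4.3.

*The non-rational case.* Miyamoto [Mi] proved modular invariance for $C_2$-cofinite $V$ after adding pseudo-traces. For quasi-lisse $V$, modular differential equations and modular invariance are studied in [AK], [AEL] and [SYZ]. Quasimodularity of characters is known for many families through explicit formulas; see for example [AK], [BRS] and [AFM]. I know of no general congruence theorem in the non-rational case, even for the vacuum character of a $C_2$-cofinite algebra.

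### New results

Write $M_w(\Gamma')$ and $M_w^!(\Gamma')$ for the holomorphic and weakly holomorphic modular forms of weight $w$ on $\Gamma'$.

**Theorem A.** *Let $V$ be a quasi-lisse vertex operator algebra of CFT type, and let $G$ be any finite group of automorphisms. The twisted trace functions converge on $\mathbb H$, the space $\mathcal W$ is finite-dimensional, and the semisimple part of $\rho(T)$ has finite order $N$. Moreover:*

1. *There are representations $\sigma_d$ of $SL_2(\mathbb Z/N)$ such that*
$$\rho\cong\bigoplus_{d=0}^{d_0}\sigma_d\otimes\operatorname{Sym}^d(\mathbb C^2),$$
*and $N$ is the least level for which such a decomposition exists.*
2. *If $\rho(T)$ is diagonalizable, then $\ker\rho$ is a congruence subgroup of level $N$. Otherwise $\ker\rho\subset\{\pm1\}$.*
3. *For $v\in V_{[k]}$, every twisted trace function has the form*
$$Z_M(v,(g,h),\tau)=\sum_{d=0}^{d_0}\sum_{b=0}^{d}\phi_{d,b}\,E_2^{\,b},\qquad \phi_{d,b}\in M^!_{k+d-2b}(\Gamma(N)).$$
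4. *This function lies in $M_k^!(\Gamma(N))$ if and only if $\tau^{-k}Z_M(v,(g,h),-1/\tau)$ has a positive integer period, that is, has no logarithmic terms.*

Under the hypotheses of [DR], the trace functions themselves span $\mathcal W$ and have rational exponents. Then $\rho(T)$ has finite order, and part 2 gives the theorem of [DR].

Both new features of part 3 occur. The $C_2$-cofinite triplet algebra of central charge $-2$ has character $\frac12\big(\eta(2\tau)^2/\eta(\tau)^2+\eta(\tau)^2\big)$, which has mixed weight. The character of $L_{-2}(D_4)$ is $(q\frac{d}{dq}E_4)/(240\eta^{10})$, which involves $E_2$ [AK].

The arithmetic theorem behind Theorem A needs three definitions.

- A representation of $\Gamma$ is *algebraic on* a finite-index subgroup $\Gamma'$ if it agrees on $\Gamma'$ with a finite-dimensional algebraic representation of $SL_2(\mathbb C)$.
- A holomorphic function on $\mathbb H$ is *holonomic* if it satisfies a nonzero linear differential equation in $\partial=d/dj$ with coefficients in $\mathbb C(j)$.
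- Put $\vartheta_k=q\frac d{dq}-\frac k{12}E_2$ and $\vartheta^i=\vartheta_{k+2i-2}\cdots\vartheta_k$. A *monic modular equation of weight $k$* is an equation $\vartheta^nf+\sum_{i<n}m_i\vartheta^if=0$ with $m_i\in M_{2(n-i)}(\Gamma)$.

**Theorem B.** *Let $k\in\mathbb Z$ and $m\ge1$. Suppose that either*

*(a) $f\in\mathbb Z((q^{1/m}))$ converges on $\mathbb H$ and $\eta^{-2k}f$ is holonomic, or*

*(b) $f\in\mathbb C\otimes_{\mathbb Z}\mathbb Z((q^{1/m}))$ satisfies a monic modular equation of weight $k$.*

*Then, for some $N$, the span of the functions $f|_k\gamma$, $\gamma\in\Gamma$, is algebraic on $\Gamma(N)$. Also $f$ is a polynomial in $E_2$ with coefficients in $\bigoplus_wM^!_w(\Gamma(N))$.*

Components of logarithmic vector-valued modular forms of weight $k$ satisfy the holonomy condition in (a), by the Wronskian construction [KM]. So Theorem B extends the unbounded denominators theorem to the logarithmic setting.

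### Method and scope

The two main steps are a rank bound for integer power series with unipotent monodromy (Proposition 3.1) and a bounded denominators theorem for trace functions (Proposition 5.1).

The strategy of bounding a rank by an auxiliary function comes from André and [CDT]. In [CDT], the analytic gain comes from finite local monodromy. Here it comes from polynomial interpolation along a horocycle. Conjugating differential equations by automorphisms of $\mathbb C$ is an idea of Anderson and Moore [AM].

The recent preprint [Ord] obtains ordinary primes for $\Delta$ from the denominators of one logarithmic example, the antiderivative of $\Delta$. I claim nothing new about that series, and I have not compared the method of [Ord] with Section 3. I also make no claim about pseudo-trace functions that lie outside $\mathcal W$.

## 2. Preliminaries

Put $\theta=\eta^2$. It is a nowhere vanishing form of weight one, whose character is trivial on $\Gamma(12)$. We use the following published results.

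**(F1)** [CDT, Theorem 1.0.1]. A weakly holomorphic modular form of integer weight on a finite-index subgroup of $\Gamma$, with expansion in $\mathbb Z[[q^{1/m}]]$, is modular on a congruence subgroup.

**(F2)** (Chudnovsky, André, Katz; see [A, §3] and [DGS].) Let $y\in\mathbb Z[[t]]$ have positive radius of convergence and satisfy a nonzero linear differential equation over $\mathbb Q(t)$. Its minimal equation has at worst a regular singularity at $0$, with rational exponents.

**(F3)** [Ma]. The functions $\tau,E_2,E_4,E_6$ are algebraically independent over $\mathbb C$. Equivalently, so are $\tau,j,\theta,E_2$.

We also use three elementary facts.

*Holonomic functions.* They form a vector space. If $f$ is holonomic, all $f\circ\gamma$ solve the same equation, so they span a finite-dimensional space. Also $f(m\tau)$ is holonomic, since $j(m\tau)$ is algebraic over $\mathbb C(j)$.

*Monic equations.* The only singularity in $|q|<1$ of a monic modular equation of weight $k$ is a regular one at $0$. Hence any formal solution $f\in q^\alpha\mathbb C[[q^{1/m}]]$ converges on $\mathbb H$. Since $\vartheta_1\theta=0$, the function $\theta^{-k}f$ solves the same equation in weight zero. It is therefore holonomic.

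*Growth.* Let $\mathcal F$ be the field of meromorphic functions on $\mathbb H$ that are algebraic over $\mathbb C(\tau,E_2,E_4,E_6)$. It is stable under $\Gamma$ and $\partial$. Every element of $\mathcal F$ is $O(e^{C\operatorname{Im}\tau})$, for some $C$, as $\operatorname{Im}\tau\to\infty$ in a vertical strip. Indeed, it is a root of a polynomial whose nonzero coefficients have the form $q^a(p(\tau)+o(1))$, with $p$ a nonzero polynomial.

We describe a finite-dimensional $\Gamma$-stable space of functions by a column $\mathbf f$ of basis elements, writing $\mathbf f|_k\gamma=\rho(\gamma)\mathbf f$. In Sections 2 and 4, $\rho$ denotes a general representation. Finite-index subgroups of $\Gamma$ are Zariski dense in $SL_2$. So being algebraic on $\Gamma'$ passes to direct sums, subrepresentations and quotients.

**Lemma 2.1.** *Suppose that $\rho$ agrees with an algebraic representation $\pi$ on a normal subgroup $\Gamma'$ of finite index.*

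*(i) We have $\rho(\gamma)=\pi(\gamma)\sigma(\gamma)$, where $\sigma$ is a representation of $\Gamma/\Gamma'$ commuting with $\pi$. Hence $\rho\cong\bigoplus_d\sigma_d\otimes\operatorname{Sym}^d(\mathbb C^2)$, with each $\sigma_d$ trivial on $\Gamma'$.*

*(ii) If $\Gamma'=\Gamma(N')$, then the level of $\ker\sigma$ is the order $N$ of the semisimple part of $\rho(T)$.*

*Proof.* (i) The identity $\rho(\gamma)\pi(x)\rho(\gamma)^{-1}=\pi(\gamma x\gamma^{-1})$ holds for $x\in\Gamma'$, hence for all $x\in SL_2(\mathbb C)$. So $\sigma(\gamma)=\pi(\gamma)^{-1}\rho(\gamma)$ commutes with $\pi$ and is a homomorphism. Now decompose $\pi$ into isotypic components.

(ii) The semisimple part of $\rho(T)$ is $\sigma(T)$, so $N$ divides the level. For the converse we use the Fricke–Wohlfahrt argument. The kernel of $\sigma$ in $SL_2(\mathbb Z/N')$ is normal and contains each primary component of $T^N$. So we may work in one factor $SL_2(\mathbb Z/p^r)$.

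There the kernel contains all elementary matrices congruent to $1$ modulo $N$. If $p\nmid N$, these generate the factor. If $p\mid N$, every matrix congruent to $1$ modulo $N$ is a product of a lower elementary, a diagonal and an upper elementary matrix, each congruent to $1$. Finally, $\operatorname{diag}(a,a^{-1})$ with $a\equiv1\pmod N$ is the diagonal factor of $\left(\begin{smallmatrix}a&a-1\\1-a&2-a\end{smallmatrix}\right)$, which is a conjugate of $T^{a-1}$. So it too lies in the kernel. ∎

Put $\epsilon=\frac{\pi i}{6}E_2$ and $J=c\tau+d$, so that $\epsilon(\gamma\tau)=J^2\epsilon(\tau)+cJ$. A direct calculation shows that
$$\Omega(\tau)=\begin{pmatrix}1+\tau\epsilon&\tau\\ \epsilon&1\end{pmatrix}\in SL_2(\mathbb C)\quad\text{satisfies}\quad\Omega(\gamma\tau)=\gamma\,\Omega(\tau)\operatorname{diag}(J,J^{-1}).\tag{2.1}$$

**Lemma 2.2.** *Let $\rho,\pi,\Gamma'$ be as in Lemma 2.1. Let $\mathbf f$ be a column of linearly independent holomorphic functions in $\mathcal F$ with $\mathbf f|_k\gamma=\rho(\gamma)\mathbf f$. In a weight basis for $\pi$, the entries of $\boldsymbol\phi=\pi(\Omega)^{-1}\mathbf f$ are weakly holomorphic modular forms on $\Gamma'$.*

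*If a linear combination $f$ of the entries of $\mathbf f$ has a positive integer period, then*
$$f=\sum_d\sum_{b=0}^d\phi_{d,b}E_2^{\,b},\qquad\phi_{d,b}\in M^!_{k+d-2b}(\Gamma'),$$
*where $d$ runs over the integers for which $\operatorname{Sym}^d$ occurs in $\pi$.*

*Proof.* By (2.1), for all $\gamma\in\Gamma$,
$$\boldsymbol\phi(\gamma\tau)=J^k\,\pi(\operatorname{diag}(J^{-1},J))\,\sigma(\gamma)\,\boldsymbol\phi(\tau).$$
So in a summand $\operatorname{Sym}^d$, the coefficient of $e_1^be_2^{d-b}$ in $\boldsymbol\phi$ has weight $k+d-2b$ on $\Gamma'$. It is holomorphic on $\mathbb H$. It is meromorphic at every cusp, by the growth bound for $\mathcal F$.

Write $f=\ell(\mathbf f)$ with $\ell$ a linear functional. By periodicity, $\ell$ is invariant under $\pi(T^n)$ for some $n\geq1$, and hence under the whole upper unipotent subgroup. On a summand $\operatorname{Sym}^d$, it is therefore a multiple of the coefficient of $e_2^d$. That coefficient in $\pi(\Omega)e_1^be_2^{d-b}$ is $\epsilon^b$. The formula follows from $f=\ell(\pi(\Omega)\boldsymbol\phi)$. ∎

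## 3. A rank bound for unipotent monodromy

For integers $N,d\ge1$, let $\mathcal A(N,d)$ be the group of series $f\in\mathbb Z[[q]]$ that converge for $|q|<1$ and have the following property. For every $w\in\mathbb H$, the function
$$l\longmapsto f\Big(\frac{-1}{w+Nl}\Big),\qquad l\in\mathbb Z,\tag{3.1}$$
is a polynomial of degree less than $d$.

**Proposition 3.1.** *There is an absolute constant $C$ with the following property. If $f_1,\dots,f_R\in\mathcal A(N,d)$ are linearly independent over $\mathbb Q(j)$ and $R\ge2$, then*
$$R\le C(Nd)^2\log R.$$

*Proof.* Put $y_0=1/R$ and $y_1=1/(16Nd)$. We may assume $R\ge2/y_1^2$, since otherwise the bound holds. Thus $y_0\le y_1^2/2$.

Let $D$ be an integer tending to infinity, with all other data fixed. Below, the constants $C_i$ are absolute, and $A,A'\geq1$ are independent of $D$.

*Step 1: an auxiliary function.* The $\nu$-th coefficients of $\Delta$ and $E_4^3$ are $O((\nu+1)^{11})$. So on $\operatorname{Im}\tau\ge y_0$, both forms are bounded by $Q=C_0R^{12}$. Consider the $U=R(D+1)$ series
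$$\Delta^bE_4^{3(D-b)}f_i=\Delta^Dj^{D-b}f_i\in\mathbb Z[[q]],\qquad0\le b\le D,\quad 1\le i\le R.$$
They are linearly independent over $\mathbb Q$ and bounded by $AQ^D$ on that region. By Cauchy's estimate, their first $\lfloor U/2\rfloor$ coefficients are at most $B=AQ^De^{\pi(D+1)}$ in absolute value.

Siegel's lemma gives a nontrivial integer combination $F$ of these series, with multipliers at most $UB$ in absolute value, whose first $\lfloor U/2\rfloor$ coefficients vanish. Thus
$$F=a_nq^n+\cdots,\qquad |a_n|\ge1,\qquad n\ge RD/2.$$
The supremum $S$ of $|F|$ on $\operatorname{Im}\tau\ge y_0$ is at most $U^2BAQ^D$. Hence
$$\log S\le C_1D\log R+o(D).$$
The maximum principle for $F/q^n$ gives
$$|F(\tau)|\le S\,e^{-2\pi n(\operatorname{Im}\tau-y_0)}\qquad(\operatorname{Im}\tau\ge y_0).\tag{3.2}$$

*Step 2: a better bound on a short segment.* Let $\tau=x+iy_1$ with $2y_1\le x\le3y_1$. Put $w=-1/\tau$ and $v=\operatorname{Im}w$. Then
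$$Nd<\frac1{10y_1}\le v\le\frac1{5y_1}.$$
Exactly $d$ integers $l$ satisfy $-Nd/2\le\operatorname{Re}w+Nl<Nd/2$. For these $l$, put $\tau_l=-1/(w+Nl)$. Since $v^2\le|w+Nl|^2\le2v^2$, we have
$$2y_1\le\operatorname{Im}\tau_l\le10y_1.$$

Because $j$ is $\Gamma$-invariant, $F/\Delta^D$ has the polynomial property (3.1). Lagrange interpolation from these $d$ values of $l$ to the value $l=0$ gives
$$F(\tau)=\sum_l\lambda_l\Big(\frac{\Delta(\tau)}{\Delta(\tau_l)}\Big)^DF(\tau_l).$$
The integers $l$ are bounded in terms of $N$ and $d$. So $\sum|\lambda_l|\le A'$, uniformly in $x$ and $D$.

The points $\tau$ and $\tau_l$ are $\Gamma$-equivalent, and $(\operatorname{Im}\tau)^6|\Delta(\tau)|$ is $\Gamma$-invariant. Hence $|\Delta(\tau)/\Delta(\tau_l)|\le10^6$. Applying (3.2) at each $\tau_l$ gives
$$|F(x+iy_1)|\le A'\,10^{6D}\,S\,e^{-2\pi n(2y_1-y_0)}\qquad(2y_1\le x\le3y_1).\tag{3.3}$$

*Step 3: Jensen's inequality.* Use (3.3) on its interval, which has length $y_1$, and use (3.2) on the rest of $[0,1]$. This gives
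$$\begin{aligned}0\le\log|a_n|&\le2\pi ny_1+\int_0^1\log|F(x+iy_1)|\,dx\\&\le\log S+2\pi n(y_0-y_1^2)+y_1(6D\log10+\log A').\end{aligned}$$
Since $y_0\le y_1^2/2$ and $n\ge RD/2$, we obtain
$$\tfrac\pi2RDy_1^2\le C_2D\log R+o(D).$$
Divide by $D$ and let $D\to\infty$. ∎

The exponent $2$ of $d$ is optimal, as the monomials in $\Delta$ and $E_2$ show. The bound therefore leaves no room for a third independent function. This is how it is used next.

## 4. Proof of Theorem B

**Step 0: reductions.** In case (b), write $f=\sum_{i=1}^rc_if_i$, where $f_i\in\mathbb Z((q^{1/m}))$ and the $c_i$ are linearly independent over $\mathbb Q$. For $\iota\in\operatorname{Aut}(\mathbb C)$, the series $f^\iota=\sum\iota(c_i)f_i$ satisfies the conjugate monic modular equation.

The vectors $(\iota(c_i))_i$ span $\mathbb C^r$. Indeed, their span is stable under $\operatorname{Aut}(\mathbb C)$, hence is defined over $\mathbb Q$, and it lies in no rational hyperplane. So each $f_i$ is a linear combination of the $f^\iota$, and satisfies (a). The conclusions for the $f_i$ imply those for $f$.

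We may therefore assume (a). Replacing $f$ by $\theta^{-k}f$ twists the representation by a character trivial on $\Gamma(12)$. So we may also assume $k=0$. Let $E$ be the span of the functions $f\circ\gamma$.

**Step 1: $f$ is algebraic over $\mathbb C(j,\theta,E_2)$.** The functions $j(\tau/m)$, $\theta(\tau/m)$ and $E_2(\tau/m)-mE_2(\tau)$ are modular on a finite-index subgroup. So they are algebraic over $\mathbb C(j,\theta)$. For this step we may therefore replace $f(\tau)$ by $f(m\tau)$ and assume $f\in\mathbb Z((q))$.

Put $t=1/j$, so that $\mathbb Z[[t]]=\mathbb Z[[q]]$. Choose $a\ge0$ with $t^af\in\mathbb Z[[t]]$. This series converges near $t=0$ and satisfies a linear differential equation over $\mathbb C(t)$. Since its coefficients are rational, it satisfies one over $\mathbb Q(t)$.

Its minimal equation is also satisfied by $t(w)^af(-1/w)$. By (F2), there are $N$ and $d$ such that, for large $\operatorname{Im}w$,
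$$f(-1/w)=\sum_{i<d}w^ip_i(w),\qquad p_i(w+N)=p_i(w).$$
Thus the $d$-th difference of $f(-1/w)$ with step $N$ vanishes for large $\operatorname{Im}w$. By analytic continuation it vanishes on $\mathbb H$. So $f$ has property (3.1).

For $\Delta$ and $E_2$, the function (3.1) is a polynomial of degree at most $12$ and $2$ respectively. Hence, with $d'=14+12a+d$, the $n^3$ series
$$\Delta^xE_2^{\,y}(\Delta^af)^z,\qquad0\le x,y,z<n,$$
lie in $\mathcal A(N,d'n)$. If $f$ were transcendental over $\mathbb C(j,\theta,E_2)$, they would be linearly independent over $\mathbb Q(j)$, by (F3). Proposition 3.1 would then give $n^3=O(n^2\log n)$, which is false.

It follows that $E\subset\mathcal F$.

**Step 2: $E$ is algebraic on a subgroup of finite index.** Let
$$E^+=E+\operatorname{span}(E_4,\tau E_4,\dots,\tau^4E_4)\subset\mathcal F.$$
The second space on the right is a copy of $\operatorname{Sym}^4$. Let $\mathbf f^+$ be a basis column of $E^+$, of length $r$, with representation $\rho^+$. Its Wronskian matrix
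$$Y=(\mathbf f^+,\partial\mathbf f^+,\dots,\partial^{r-1}\mathbf f^+)$$
lies in $GL_r(\mathcal F)$ and satisfies $Y(\gamma\tau)=\rho^+(\gamma)Y(\tau)$.

Let $X\subset\mathbb A^1\times GL_r$ be the Zariski closure of the points $(j(\tau),Y(\tau))$ at which $Y$ is finite and invertible. Its coordinate ring embeds in $\mathcal F$. So $X$ is irreducible of dimension at most $4$. Since $j$ is nonconstant, the nonempty fibres of $X\to\mathbb A^1$ have dimension at most $3$. The Zariski closure of $\rho^+(\Gamma)$ acts freely on these fibres by left multiplication. It therefore has dimension at most $3$.

Let $\mathbf G$ be the Zariski closure of $\{(\rho^+(\gamma),\gamma)\}$ in $GL_r\times SL_2$. Because $\operatorname{Sym}^4$ occurs in $\rho^+$, the first projection has finite kernel. Hence $\dim\mathbf G\le3$. The second projection is surjective, so $\mathbf G^0\to SL_2$ is an isogeny. It is an isomorphism, since $SL_2$ is simply connected.

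Thus $E^+$, and with it $E$, is algebraic on the normal finite-index subgroup
$$\Gamma'=\{\gamma\in\Gamma(12):(\rho^+(\gamma),\gamma)\in\mathbf G^0\}.$$
Lemma 2.2 now gives a finite expansion
$$f=\sum_{a\in\mathbb Z,\ b\ge0}u_{a,b}\,\theta^aE_2^{\,b},\qquad u_{a,b}\in M_0^!(\Gamma').\tag{4.1}$$

**Step 3: the $u_{a,b}$ are congruence modular functions.** Enlarge $m$ so that $12\mid m$ and all $u_{a,b}$ lie in $\mathbb C((x))$, where $x=q^{1/m}$. By (F3), $\theta$ and $E_2$ are algebraically independent over the algebraic closure of $\mathbb C(j)$ in $\mathbb C((x))$. So (4.1) is the only expansion of $f$ of this shape with coefficients in that closure.

The group $\operatorname{Aut}(\mathbb C)$, acting on coefficients, preserves that closure and fixes $f$, $\theta$ and $E_2$. Hence $u_{a,b}\in\mathbb Q((x))$.

Each $u_{a,b}$ is holomorphic on $\mathbb H$, so it is integral over $\mathbb C[j]$. Applying a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to a monic equation shows that it is integral over $\mathbb Q[j]$.

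Let $K$ be a finite Galois extension of $\mathbb Q(j)$ containing all $u_{a,b}$. Treating $\theta$ and $E_2$ as indeterminates, $K(\theta,E_2)/\mathbb Q(j,\theta,E_2)$ is Galois with the same group. By (4.1), an element of this group that fixes $f$ fixes every $u_{a,b}$. Therefore
$$u_{a,b}\in\mathbb Q(j,\theta,E_2,f)\subset\operatorname{Frac}\big(\mathbb Q\otimes\mathbb Z((x))\big).$$
The ring $\mathbb Q\otimes\mathbb Z((x))$ is a localization of the unique factorization domain $\mathbb Z[[x]]$, so it is integrally closed. It contains $\mathbb Q[j]$, and hence it contains $u_{a,b}$.

Multiply $u_{a,b}$ by a suitable nonzero integer and a power of $\Delta$, and apply (F1). We find a multiple $N$ of $12$ such that all $u_{a,b}$ lie in $M^!_0(\Gamma(N))$. This proves the assertion about $f$.

**Step 4: $E$ is algebraic on $\Gamma(N)$.** Let $K_N$ be the field of modular functions on $\Gamma(N)$. The field $K_N(\theta,E_2,\tau)$ is $\Gamma$-stable and contains $f$. So it contains $E$.

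Let $\mathbf f$ be a basis column of $E$, and let $\pi$ be the algebraic representation supplied by Step 2. Put
$$\widetilde\Omega=\Omega\operatorname{diag}(\theta^{-1},\theta),\qquad\mathbf u=\pi(\widetilde\Omega)^{-1}\mathbf f.$$
By Lemma 2.2, the entries of $\mathbf u$ are modular functions on $\Gamma'$, so they are algebraic over $K_N$. They also lie in $K_N(\theta,E_2,\tau)$, which is purely transcendental over $K_N$. Hence they lie in $K_N$.

By (2.1), $\widetilde\Omega(\gamma\tau)=\gamma\widetilde\Omega(\tau)$ for $\gamma\in\Gamma(12)$. Therefore $\mathbf f(\gamma\tau)=\pi(\gamma)\mathbf f(\tau)$ for all $\gamma\in\Gamma(N)$. ∎

## 5. Trace functions have bounded denominators

Put $\kappa=|G|$, and let $g,h,M,\psi$ be as in Section 1. Write
$$M=\bigoplus_{n\in\frac1\kappa\mathbb Z_{\ge0}}M_{\lambda+n},\qquad M_\lambda\neq0.$$
The next result does not assume that $V$ is defined over a number field.

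**Proposition 5.1.** *Let $V$ be strongly finitely generated and of CFT type, and let $v\in V$. The numbers*
$$t_n=\operatorname{tr}_{M_{\lambda+n}}o(v)\psi$$
*generate a finitely generated subgroup of $\mathbb C$.*

*Proof.* We may assume $v\in V_w$. By Schur's lemma, we may rescale $\psi$ so that $\psi^\kappa=1$. Choose finitely many strong generators that are homogeneous of positive weight and are eigenvectors of $g$ and $h$.

A *word* $W$ is a product of modes of these generators. Its *size* $|W|$ is the sum of the weights of the generators occurring in it. This is the standard filtration of [Li]. Let $\mathcal U_p$ be the $\mathbb Z$-span of the words of size at most $p$. Products of additive groups denote the groups generated by the products.

*Step 1. For each $u\in V_p$, there is a finitely generated group $\Lambda_u\subset\mathbb C$ such that*
$$u_{(r)}\xi\in\Lambda_u\,\mathcal U_p\,\xi\qquad\text{for all }r\text{ and all }\xi\in M.\tag{5.1}$$

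We use induction on $p$. The case $p=0$ is clear. For $p>0$, it suffices to treat $u=a_{(i)}b$, where $a$ is a generator, $i\le-1$, and $b$ is a monomial in the generators. Then $\operatorname{wt}a+\operatorname{wt}b\le p$ and $\operatorname{wt}b<p$.

Fix $\alpha\in\mathbb Q$ such that the modes of $a$ on $M$ are indexed by $\alpha+\mathbb Z$. The twisted Jacobi identity gives
$$\sum_{l\ge0}\binom\alpha l(a_{(i+l)}b)_{(r-l)}=\sum_{l\ge0}(-1)^l\binom il\Big(a_{(\alpha+i-l)}b_{(r-\alpha+l)}-(-1)^ib_{(r-\alpha+i-l)}a_{(\alpha+l)}\Big).$$
Applied to $\xi$, the right side is a finite sum lying in $\Lambda_b\mathcal U_p\xi$. On the left, the term $l=0$ is $u_{(r)}$. The other terms involve finitely many vectors of weight less than $p$, with coefficients independent of $r$. This proves (5.1).

*Step 2: the constants.* For generators $a$ and $a'$,
$$[a_{(r)},a'_{(r')}]=\sum_{l\ge0}\binom rl(a_{(l)}a')_{(r+r'-l)}.$$
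Only finitely many $l$ occur, and $\binom rl\in(\kappa^ll!)^{-1}\mathbb Z$. So by (5.1), there is one finitely generated group $\Lambda\subset\mathbb C$ with
$$[a_{(r)},a'_{(r')}]\xi\in\Lambda\,\mathcal U_{\operatorname{wt}a+\operatorname{wt}a'-1}\,\xi\tag{5.2}$$
for all generators $a,a'$ and all $r,r',\xi$.

Choose a basis $(\xi_i)$ of $M_\lambda$ consisting of eigenvectors of $\psi$. Enlarge $\Lambda$ so that it contains $\Lambda_v$, the $\kappa$-th roots of unity, and the matrix entries of $o(a)$ on $M_\lambda$ for each generator $a$.

Let $s$ be an indeterminate, and let $B\subset\mathbb C[s]$ be the ring generated by $s\Lambda$. It is a finitely generated $\mathbb Z$-algebra containing $s$. Let $\mathcal L\subset M[s]$ be the $B$-span of the vectors $s^{|W|}W\xi_i$.

*Step 3. The module $\mathcal L$ is spanned by those $s^{|W|}W\xi_i$ for which every mode in $W$ strictly raises the $L(0)$-weight.*

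We use induction on $|W|$. By (5.2), exchanging two adjacent modes changes $s^{|W|}W\xi_i$ by an element of
$$(s\Lambda)\,s^{|W|-1}\,\mathcal U_{|W|-1}\,\xi_i.$$
The induction hypothesis covers such elements. If $W$ contains a mode that does not raise the weight, move it to the right end. There it either kills $\xi_i$ or maps it into $\sum_{i'}\Lambda\xi_{i'}$. Removing this mode lowers the size by at least one, so the induction hypothesis applies again. This proves the claim.

*Step 4: $s^{w+2}t_n$ is integral over $B$.* Only finitely many words in raising modes raise the weight by a given amount $n$. Hence $\mathcal L_n=\mathcal L\cap M_{\lambda+n}[s]$ is a finitely generated $B$-module. By (5.1) and irreducibility, it spans $M_{\lambda+n}\otimes\mathbb C(s)$.

The operators $s\psi$ and $s^{w+1}o(v)$ preserve $\mathcal L_n$. By Cayley–Hamilton, the eigenvalues of $s^{w+2}o(v)\psi$ are integral over $B$. So is their sum $s^{w+2}t_n$.

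*Step 5: $t_n$ lies in $K=\mathbb Q(\Lambda)$.* Let $M_K$ be the $K$-span of the vectors $W\xi_i$. Setting $s=1$ in Step 3 shows that $M_K\cap M_\lambda=\bigoplus_i K\xi_i$.

Let $(\xi_i^*)$ be the dual basis, extended by zero on the other weight spaces. The functionals $\xi\mapsto\xi_i^*(W\xi)$ take values in $K$ on $M_K$. By irreducibility, they separate the points of $M$. Hence vectors of $M_K$ that are independent over $K$ are independent over $\mathbb C$.

Thus $M_K\cap M_{\lambda+n}$ is a $K$-form of $M_{\lambda+n}$. It is stable under $o(v)\psi$, so $t_n\in K$.

*Step 6: conclusion.* The integral closure $\widetilde B$ of $B$ in its fraction field $K(s)$ lies in $K[s]$. It is a finite $B$-module, because $B$ is a domain of finite type over $\mathbb Z$ [St, Tag 0335].

In each degree, the coefficients of elements of $B$ form a finitely generated group. The same is therefore true of $\widetilde B$. By Steps 4 and 5, every $t_n$ is the coefficient of $s^{w+2}$ in an element of $\widetilde B$. ∎

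## 6. Proof of Theorem A

### Differential equations

This subsection adapts the arguments of [Z], [DLM] and [AK]. Fix commuting $g,h$, and put $H=\langle g,h\rangle$. Let $V^\mu$ be the eigenspace for a character $\mu$ of $H$. Write $a[n]$ for the modes of Zhu's square-bracket vertex operator algebra, which is isomorphic to $V$.

We use the twisted Zhu recursions [DLM, §§4, 5 and 8]. There are forms $A_l,B_l^\mu,C_l\in M_l(\Gamma(\kappa))$, independent of $M$, such that $S=Z_M(\,\cdot\,,(g,h),\tau)$ satisfies
$$S(a[0]b)=0,\qquad S(a[-2]b)=\sum_{l\ge1}A_l\,S(a[l-2]b)\qquad(a\in V^H),\tag{6.1}$$
$$S(a[-1]b)=\sum_{l\ge1}B^\mu_l\,S(a[l-1]b)\qquad(a\in V^\mu,\ \mu\ne1),\tag{6.2}$$
$$\vartheta_kS(b)=S(L[-2]b)+\sum_{l\ge1}C_l\,S(L[l-2]b)\qquad(b\in V_{[k]}).\tag{6.3}$$
The coefficients are explicit Eisenstein series or zero. These are identities of formal series. Their proofs use the Jacobi identity and cyclicity of the trace, and need neither rationality nor $C_2$-cofiniteness.

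We also use a theorem of Etingof and Schedler ([ES, Corollary 1.3], with its extension there to non-reduced schemes). Let a finite group $H$ act on a finitely generated Poisson algebra $P$ whose spectrum has finitely many symplectic leaves. Then $P/\{P^H,P\}$ is finite-dimensional.

Apply this to the $C_2$-algebra of the square-bracket structure. It shows that
$$V'=\operatorname{span}\{a[0]b:a\in V^H,\ b\in V\}+\operatorname{span}\{a[-2]b:a,b\in V\}$$
has finite codimension in $V$. Choose $v_i\in V_{[k_i]}$, for $1\le i\le r$, spanning $V/V'$.

Since $a[-2]b=(L[-1]a)[-1]b$, relations (6.1) and (6.2) express the value of $S$ on a homogeneous vector of $V'$ through its values on vectors of lower weight. Induction on the weight gives
$$S(v)=\sum_im_{v,i}\,S(v_i),\qquad v\in V_{[k]},\quad m_{v,i}\in M_{k-k_i}(\Gamma(\kappa)),\tag{6.4}$$
with $m_{v,i}$ independent of $S$.

**Lemma 6.1.** *For $v\in V_{[k]}$, the series $Z_M(v,(g,h),\tau)$ satisfies a monic modular equation of weight $k$. In particular, it converges on $\mathbb H$. The space $\mathcal W$ is finite-dimensional.*

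*Proof.* Let $S$ be the trace function, and put $\mathcal N_w=\sum_iM_{w-k_i}(\Gamma(\kappa))S(v_i)$. The graded module $\bigoplus_w\mathcal N_w$ is finitely generated over $\mathbb C[E_4,E_6]$. By (6.3) and (6.4), $\vartheta^nS(v)\in\mathcal N_{k+2n}$ for all $n$. The ascending chain condition gives a monic equation.

Let $\mathcal C(g,h)$ be the space of all functions on $V\times\mathbb H$, linear in $V$ and holomorphic in $\tau$, that satisfy (6.1)–(6.3). By (6.4), such a function is determined by its values at $v_1,\dots,v_r$. By (6.3), these values solve a fixed first-order linear system on $\mathbb H$. So $\dim\mathcal C(g,h)\le r$.

The relations are preserved by $\Gamma(\kappa)$. Hence $\mathcal W$ lies in the finite sum of the spaces $\mathcal C(g,h)|\gamma$, over commuting pairs $(g,h)$ and $\gamma\in\Gamma(\kappa)\backslash\Gamma$. ∎

### Rational exponents

The next lemma follows the idea of [AM]; see also [RR].

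**Lemma 6.2.** *The number $\alpha=\lambda-c_V/24$ is rational.*

*Proof.* By Lemma 6.1 with $h=1$ and $v=\mathbf 1$, the character $\chi=q^\alpha\sum_n(\dim M_{\lambda+n})q^n$ satisfies a monic modular equation of weight zero.

Suppose $\alpha\notin\mathbb Q$. Choose $\iota\in\operatorname{Aut}(\mathbb C)$ with $\beta=\iota(\alpha)-\alpha\ne0$. Applying $\iota$ to the recursion for the coefficients shows that $q^\beta\chi$ satisfies the conjugate equation. So $q^\beta$ is a quotient of two holonomic functions. Its $\Gamma$-translates therefore generate a field of finite transcendence degree.

These translates include $\exp(-2\pi i\beta/(\tau+l))$ for all $l\in\mathbb Z$. Each has an essential singularity at a point where all the others are holomorphic. So they are algebraically independent, a contradiction. ∎

### Completion of the proof

By Proposition 5.1 and Lemma 6.2, each $Z_M(v,(g,h),\tau)$ lies in $\mathbb C\otimes\mathbb Z((q^{1/m}))$ for some $m$. By Lemma 6.1, Theorem B(b) applies to it when $v\in V_{[k]}$. So it lies in $\mathcal F$, and its translates span a representation that is algebraic on a principal congruence subgroup.

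The finite-dimensional $\Gamma$-module $\mathcal W$ is generated by finitely many trace functions. Evaluation at finitely many suitable square-bracket homogeneous vectors is injective on $\mathcal W$. It embeds $\mathcal W$ equivariantly in a finite direct sum of spaces, each a finite sum of representations of the kind just described. Hence $\rho$ agrees with an algebraic representation $\pi$ on some $\Gamma(N')$.

*Part 1.* This is Lemma 2.1, which also shows that $N$ is finite and that $\rho=\pi$ on $\Gamma(N)$.

*Part 2.* The unipotent part of $\rho(T)$ is $\pi(T)$. If it is trivial, only $d=0$ occurs, and $\ker\rho=\ker\sigma$ has level $N$. Otherwise some $d>0$ occurs. Then $\rho(\gamma)=1$ forces $\operatorname{Sym}^d(\gamma)$ to be scalar, so $\gamma=\pm1$.

*Part 3.* Let $f=Z_M(v,(g,h),\tau)$. The span of the $f|_k\gamma$ is a subquotient of $\mathcal W$, so it is algebraic on $\Gamma(N)$ and involves only $d\le d_0$. By Lemma 6.2, $f$ has a positive integer period. Apply Lemma 2.2 with $\Gamma'=\Gamma(N)$.

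*Part 4.* Necessity is clear. Conversely, suppose that $\tau^{-k}f(-1/\tau)$ has a positive integer period. Then $f$ is fixed by a nontrivial upper unipotent element and a nontrivial lower unipotent element of $\Gamma(N)$. These generate a Zariski dense subgroup of $SL_2$. Since the action of $\Gamma(N)$ is algebraic, all of $\Gamma(N)$ fixes $f$. Finally, $f$ is meromorphic at the cusps because $f\in\mathcal F$. ∎
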